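\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\poly}{\operatorname{poly}}
\newcommand{\dbl}{\mathrm{dbl}}
\newcommand{\Perm}{\operatorname{Perm}}

\title{The Order of Magnitude of Davenport-Schinzel Sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the maximum length $\lambda_s(n)$ of an order-$s$ Davenport-Schinzel sequence up to a constant factor, for every fixed $s$. For $s\ge6$ the previous bounds were a factor $2^{O(\alpha^{t-1}(n))}$ apart, where $t=\lfloor (s-2)/2\rfloor$. We do the same for double DS sequences and for (double) formation-free sequences. It follows that $\lambda_s(n)=\Theta(\alpha(n)\lambda_{s-1}(n))$ for every odd $s\ge3$, and that doubling changes each of these extremal functions by only a constant factor.
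\end{abstract}

\section{Introduction}

A Davenport-Schinzel (DS) sequence of order $s$ has no immediate repetitions and no alternating subsequence $abab\cdots$ of length $s+2$~\cite{DS65}. Its maximum length over $n$ symbols, $\lambda_s(n)$, is also the worst-case complexity of the lower envelope of $n$ continuous functions that pairwise meet at most $s$ times. The order of magnitude of $\lambda_s(n)$ is known for $s\le5$. At higher orders the known bounds give the leading term of $\log(\lambda_s(n)/n)$. We determine the order of magnitude for all $s$, for $\lambda_s$ and for each of its relatives in Pettie's omnibus theorem~\cite{Pet15b}. There are three obstacles.

\paragraph{Exact Multiplicities.} Each row of Ackermann's function comes with a critical number of occurrences per symbol. The critical numbers at one order are roughly products of those at lower orders, so small errors compound. We compute these numbers exactly. The delicate case is that of odd $s$, where an optimal construction lets precisely $2s-4$ occurrences of each symbol escape the usual nesting of symbols in a block.

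\paragraph{Between the Rows.} When $s\ge6$, the ratio $\lambda_s(n)/n$ grows by an unbounded factor on ranges where the inverse-Ackermann function $\alpha(n)$ is constant. We show that on such a range it follows a rescaled copy of the same ratio at a lower order.

\paragraph{Doubling.} Doubled patterns could have larger critical numbers. We show that the excess does not compound.

\subsection{Sequence Notation and Terminology}

We write $|S|$ for the length of $S$ and $\|S\|$ for the size of its alphabet. A \emph{block} is a possibly empty string of distinct symbols. A sequence is \emph{$r$-sparse} if equal symbols are at distance at least $r$. Its \emph{projection} onto a set of symbols is the subsequence formed by those symbols.

The set $\Perm_{r,s+1}$ consists of the \emph{formations} $\sigma_1\cdots\sigma_{s+1}$, where each $\sigma_l$ is a permutation of the same $r$ symbols. In $\Perm^{\dbl}_{r,s+1}$, each of $\sigma_2,\ldots,\sigma_s$ instead contains every symbol twice. The maximum lengths of $r$-sparse sequences over $n$ symbols that avoid these sets as subsequences are $\Lambda_{r,s}(n)$ and $\Lambda^{\dbl}_{r,s}(n)$. Similarly, $\lambda_s^{\dbl}(n)$ is the maximum length of a 2-sparse sequence avoiding $abbaabb\cdots$, a pattern with $s+2$ runs, all of length two except the first and last.

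Fix $r\ge2$. When $r=2$, a sequence has \emph{order $s$} if it avoids the alternation of length $s+2$, and \emph{double order $s$} if it avoids the doubled alternation. When $r\ge3$, these terms mean that it avoids $\Perm_{r,s+1}$ and $\Perm^{\dbl}_{r,s+1}$, respectively. Neither term implies sparseness. Let $\Gamma_s(n)$ be the maximum of $|S|/\|S\|$ over $r$-sparse sequences of double order $s$ with at most $n$ symbols.

We also fix an integer $c\ge5$ exceeding all orders under discussion. Hidden constants, including those in $\poly(\cdot)$, may depend on $r$ and $c$. They never depend on the Ackermann parameters $i$ and $j$ unless we say so.

\subsection{Ackermann's Function and Earlier Bounds}

Let $A_1(j)=2^j$. For $i\ge2$ let $A_i(0)=1$ and $A_i(j)=A_{i-1}(A_i(j-1))$. Define
\[
\alpha_i(n)=\min\{j: A_i(j)\ge n\},\qquad
\alpha(n,m)=\min\{i: A_i(\max\{3,\lceil n/m\rceil\})\ge m\},
\]
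and $\alpha(n)=\alpha(n,n)$. Thus $\alpha_1=\lceil\log_2\rceil$ and $\alpha_2=\log^*$. We freely use the following standard facts: each $A_i(j)$ is a power of two, $A_i(1)=2$, $A_i(j)^b\le A_i(bj)$, and $A_i(j+1)\le A_{i+1}(j)$ for $j\ge3$.

Pettie's omnibus theorem builds on work of Hart and Sharir~\cite{HS86}, Agarwal, Sharir, and Shor~\cite{ASS89}, Klazar~\cite{Kla92}, Nivasch~\cite{Niv10}, Cibulka and Kyn\v{c}l~\cite{CK12}, and Pettie~\cite{Pet15a}. We state it together with the other facts that we take from the same paper.

\begin{theorem}[\cite{Pet15b}]\label{thm:old}
Let $t=\lfloor(s-2)/2\rfloor$. Each of $\lambda_s,\lambda_s^{\dbl},\Lambda_{2,s},\Lambda_{2,s}^{\dbl}$ is
\[
\begin{cases}
\Theta(n)& s\le2\\
\Theta(n\alpha(n))&s=3\\
\Theta(n2^{\alpha(n)})&s=4\\
\Theta(n\alpha(n)2^{\alpha(n)})&s=5\\
n\cdot2^{\alpha^t(n)/t!+O(\alpha^{t-1}(n))}&s\ge6.
\end{cases}
\]
For $r\ge3$ the same holds for $\Lambda_{r,s}$ and $\Lambda^{\dbl}_{r,s}$, except that they are $n\cdot2^{\alpha^t(n)(\log\alpha(n)+O(1))/t!}$ at odd $s\ge5$. Moreover, $\lambda_s\le\Lambda_{2,s}\le\Lambda^{\dbl}_{2,s}=O(\lambda^{\dbl}_s)$. A sequence of double order $s$ with $n$ symbols and $m$ blocks has length $O(n+m)$ if $s\le2$, and $O(n\alpha(n,m)+m)$ if $s=3$.
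\end{theorem}

To our knowledge these are still the best published bounds for fixed $s$; see the recent account in~\cite{GP26}. For orders that grow with $n$, see~\cite{WP18,Gen26}. Nivasch~\cite[\S8]{Niv10} and Pettie~\cite[Remark 1.1]{Pet15a} observe that an expression in $\alpha(n)$ alone cannot eliminate the error term at $s\ge6$. Our bounds use the row inverses $\alpha_i$ as well.

\subsection{New Results}

Call the order $s$ \emph{exceptional} if $r=2$ and $s\ge5$ is odd. Define
\[
s'=\begin{cases}s-3&\text{$s$ exceptional}\\ s-2&\text{otherwise,}\end{cases}
\qquad
F_{s,i}=\begin{cases}2s-4&\text{$s$ exceptional and $i\ge1$}\\0&\text{otherwise.}\end{cases}
\]
Let $K_{1,i}=1$ and $K_{2,i}=2$. For $s\ge3$ let $K_{s,0}=2$ and, for $i\ge1$,
\begin{equation}\label{eq:K}
K_{s,i}=2K_{s-1,i}+F_{s,i-1}K_{s-2,i}+(K_{s,i-1}-2-F_{s,i-1})K_{s',i}.
\end{equation}
For example, $K_{s,1}=2^{s-1}$, $K_{3,i}=2i+2$, and $K_{4,i}=10\cdot2^i-4i-8$. Finally, let $G_1=G_2=1$, $G_3=\alpha$, and, for $s\ge4$,
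\begin{equation}\label{eq:G}
G_s(n)=K_{s,i}\cdot G_{s'}(\alpha_i(n)),\qquad\text{where } A_i(s'+2)\le n<A_{i+1}(s'+2).
\end{equation}
For $n<A_1(s'+2)$ put $G_s(n)=1$. There are two versions of $K$ and $G$, one for $r=2$ and one shared by all $r\ge3$.

\begin{theorem}\label{thm:main}
For every fixed $s\ge1$,
\begin{align*}
\lambda_s(n),\ \lambda^{\dbl}_s(n),\ \Lambda_{2,s}(n),\ \Lambda^{\dbl}_{2,s}(n)&=\Theta(nG_s(n))&&\text{with $r=2$,}\\
\Lambda_{r,s}(n),\ \Lambda^{\dbl}_{r,s}(n)&=\Theta(nG_s(n))&&\text{for each fixed $r\ge3$.}
\end{align*}
\end{theorem}

For instance, if $A_i(6)\le n<A_{i+1}(6)$ then
\[
\lambda_6(n)=\Theta\bigl(n\cdot10^i\,2^{i(i+1)/2}\,2^{\alpha(\alpha_i(n))}\bigr),\qquad
\lambda_7(n)=\Theta\bigl(n\cdot i\,10^i\,2^{i(i+1)/2}\,2^{\alpha(\alpha_i(n))}\bigr).
\]
The following estimates for the coefficients are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:K}
Let $i\ge1$. For $s\ge3$ we have $2K_{s-1,i}\le K_{s,i}\le K_{s,i-1}K_{s-1,i}$. For $s\ge4$ and $t=\lfloor(s-2)/2\rfloor$:
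\begin{enumerate}
\item $\log K_{s,i}=\Theta(i^t\log 2i)$ if $r\ge3$ and $s$ is odd, and $\log K_{s,i}=\Theta(i^t)$ otherwise.
\item $K_{s,i}\ge2K_{s,i-1}$ and $K_{s,i}=\Theta(K_{s,i-1}K_{s',i})$.
\item If $s$ is exceptional then $K_{s,i}=(2i+O(1))K_{s-1,i}$.
\end{enumerate}
\end{lemma}

An exceptional $s$ satisfies $s'=(s-1)'$, and the index $i$ in (\ref{eq:G}) is $\alpha(n)+O(1)$. We can therefore compare consecutive orders that Theorem~\ref{thm:old} does not tell apart.

\begin{corollary}
For every odd $s\ge3$, $\lambda_s(n)=\Theta(\alpha(n)\lambda_{s-1}(n))$.
\end{corollary}

Theorem~\ref{thm:main} rests on the fact that (\ref{eq:K}) is exact.

\begin{theorem}\label{thm:threshold}
Fix $s\ge3$ and $i\ge1$. Let $N_k(m)$ be the largest number of symbols in an $m$-block sequence of order $s$ in which every symbol occurs at least $k$ times. As $m\to\infty$, with constants that may depend on $i$,
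\[
N_k(m)\ge m\cdot2^{\Omega(\alpha_i(m))}\ \text{ if }k\le K_{s,i},\qquad
N_k(m)=O(m\,\alpha_i(m)^s)\ \text{ if }k>K_{s,i}.
\]
\end{theorem}

Much of our framework is inherited. At non-exceptional orders, (\ref{eq:K}) is Nivasch's upper bound recurrence~\cite{Niv10}, which he matched at order 3. Counting symbols of large multiplicity is also his method, adapted from Alon et al.~\cite{AKNSS08}. Composition and shuffling go back to~\cite{HS86,ASS89}. Nesting, feathers, and the device of raising Ackermann's function to a power $c$ are due to Pettie~\cite{Pet15a}, whose order-5 construction already expands end occurrences by sequences of order $s-1$. Our treatment of doubling starts from the recurrences of~\cite{Pet15b}. The main new ingredients are the shuffle of Section~\ref{sec:shuffle}, the coloring and weights of Section~\ref{sec:exact} that match it, and an error term independent of $i$ in Section~\ref{sec:double}.

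\subsection{Organization}

Section~\ref{sec:lower} contains the constructions and Section~\ref{sec:basic} the decompositions used for upper bounds. Theorem~\ref{thm:threshold} is completed in Section~\ref{sec:exact}. Section~\ref{sec:double} treats doubled patterns, and Section~\ref{sec:final} proves Theorem~\ref{thm:main}. Open problems appear in Section~\ref{sec:concl}.

\section{Lower Bounds on Multiplicities}\label{sec:lower}

We take $r=2$ until Section~\ref{sec:perm}. Write $f^{(y)}$ for the $y$-fold iterate of $f$. In this section only, put $A_0(x)=x^2$. Then $A_i(x)\ge x^2$ for $i\ge0$ and $x\ge4$, and $A_{i-1}^{(y)}(x)\le A_i^{(2)}(x+y)$ for $i\ge1$. Let $h_i=h_02^{i^c}$ for a large constant $h_0$, so that $h_i\ge K_{s,i}$ for all $s<c$.

\subsection{Composition}

A block $B$ is \emph{nested} or \emph{parallel} if no two of its symbols share another block, and its symbols can be listed as $a_1,\ldots,a_g$ so that the projection onto them has the form
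\[
a_1^*\cdots a_g^*\;B\;a_g^*\cdots a_1^*\qquad\text{or}\qquad a_1^*\cdots a_g^*\;B\;a_1^*\cdots a_g^*,
\]
respectively. The order inside $B$ is irrelevant. To \emph{substitute} a sequence $X$ with $\|X\|=|B|$ for $B$, we name its symbols after those of $B$ and put it in place of $B$. If $B$ is nested or parallel, all other nested or parallel blocks remain so.

\begin{lemma}\label{lem:sub}
Let $B$ be a block of an order-$s$ sequence. Under a suitable naming, substituting $X$ for $B$ preserves order $s$ in each of the following cases.
\begin{enumerate}
\item $B$ is nested, consists only of first or only of last occurrences, and $X$ has order $s-1$.
\item $B$ is nested, $s\ge4$, and $X$ has order $s'$.
\item $B$ is parallel, $s$ is odd, and $X$ has order $s-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only pairs inside $B$ can gain alternations. In case 1 assume by symmetry that $B$ consists of last occurrences. Name the symbols of $X$ so that they first appear in the order $a_g,\ldots,a_1$. For $a=a_u$ and $b=a_v$ with $u<v$, the projection $Y$ of $X$ onto $\{a,b\}$ begins with $b$. In case 1, $a^*b^*Y$ has at most $s+1$ runs. In case 2, $s'+1$ is odd, so $b^*Yb^*$ has at most $s'+1\le s-1$ runs. In case 3, $s-1$ is even, so $b^*Ya^*$ has at most $s-1$ runs. In the last two cases the rest of the context adds at most two runs.
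\end{proof}

A blocked sequence is \emph{$k$-regular} if every symbol occurs $k$ times and each block has a \emph{position} $p\in\{1,\ldots,k\}$ such that it consists of $p$th occurrences. Its \emph{density} is the number of symbols divided by the number of blocks.

\begin{definition}
For $s\ge3$ and $i\ge0$, an \emph{$(s,i)$-template} is a $K_{s,i}$-regular sequence of order $s$ whose blocks at the two end positions are nested. If $s\ge4$, we also require the blocks at $F_{s,i}$ designated interior positions to be parallel, and all remaining blocks to be nested.
\end{definition}

\begin{theorem}\label{thm:constr}
For every integer $h\ge h_i$ the following exist with density at least $h$.
\begin{enumerate}
\item[(a)] For $i\ge0$ and $s\ge3$, an $(s,i)$-template with at most $A_i^{(4)}(h)$ symbols.
\item[(b)] For $i\ge1$ and $s\ge1$, a $K_{s,i}$-regular sequence of order $s$ with at most $A_{i-1}^{(6s)}(h)$ symbols.
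\end{enumerate}
\end{theorem}

For (a) at $i=0$, take the entries of a $2h\times2h$ grid as symbols, and list first the rows and then the columns as blocks. We now derive (b) at level $i$ from (a) at level $i-1$. Section~\ref{sec:shuffle} then derives (a) at level $i$.

\begin{proof}[Proof of (b)]
For $s\le2$ use $(1\cdots h)$ and $(1\cdots 2h)(2h\cdots1)$. For $s\ge3$ let $k=K_{s,i-1}$ and note that $2kh\le A_{i-1}^{(2)}(h)$. By induction on $s$, the level-$i$ sequences of all smaller orders exist with density $2kh$ and at most $N=A_{i-1}^{(6s-4)}(h)$ symbols. Take an $(s,i-1)$-template with density $N$ and $n\le A_{i-1}^{(6s)}(h)$ symbols.

Using Lemma~\ref{lem:sub}, substitute sequences of order $s-1$ at the end positions, $s-2$ at the designated positions, and $s'$ elsewhere. When $s=3$ the interior blocks are left alone. For a block of length $g$, concatenate just enough copies over disjoint alphabets and delete the surplus symbols. This produces at most $(g+N)/(2kh)$ blocks. The result therefore has at most $(kn+n)/(2kh)\le n/h$ blocks, and it is $K_{s,i}$-regular by (\ref{eq:K}).
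\end{proof}

For $s\ge3$ the same estimates hold if we make no substitution at one or both end positions. The blocks there stay nested, and we call them \emph{open}.

\begin{lemma}\label{lem:reg}
Let $g\ge1$ and $m\ge A_{i-1}^{(6c)}(\max\{g,h_i\})$. The sequences of (b), with or without open ends, can be taken to have exactly $m$ blocks, exactly $gm$ symbols, and no block longer than $2kg$. Here $k$ is any upper bound on the number of occurrences of a symbol.
\end{lemma}

\begin{proof}
Start with density $4\max\{g,h_i\}$, and hence $m_0\le m/2$ blocks. Concatenate $\lfloor m/(2m_0)\rfloor$ disjoint copies, which have at least $gm$ symbols, and keep $gm$ of them. Splitting blocks to length at most $2kg$ adds at most $m/2$ blocks. Pad with empty blocks. Open blocks remain nested throughout.
\end{proof}

\subsection{Shuffling}\label{sec:shuffle}

Fix $s\ge3$, $i\ge1$, and $h\ge h_i$, and put $k=K_{s,i}$. We build an $(s,i)$-template by superimposing many sequences on the leaves of a tree. The depths at which two symbols branch will determine whether they are nested or parallel where they meet. Put
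\[
(e,E)=\begin{cases}(s-2,\,s-1)&\text{$s$ exceptional}\\(0,\,2)&\text{otherwise,}\end{cases}
\qquad\beta=(2k)^{e+1},\qquad H=2Ek\beta h.
\]

\paragraph{Classes and Chains.} A \emph{class} is a word $\kappa$ over $\{1,\ldots,E\}$ of length less than $H$. Each class receives $e+1$ \emph{depths} $x_0(\kappa)<\cdots<x_e(\kappa)$. These partition $\{1,\ldots,D\}$, where $D\le(e+1)E^H$. To fix their order, let $[\kappa]$ be the increasing list of all depths of classes with prefix $\kappa$, and require
\[
[\kappa]=\begin{cases}
x_0(\kappa),\,[\kappa1],\,x_1(\kappa),\,\ldots,\,[\kappa e],\,x_e(\kappa),\,[\kappa E]&\text{$s$ exceptional}\\
x_0(\kappa),\,[\kappa1],\,[\kappa2]&\text{otherwise.}
\end{cases}
\]
Of any two classes, one has no depth between the least and greatest depths of the other.

For each word $z$ of length $H$ and each $d\in\{1,\ldots,E\}$, the classes $\kappa$ such that $\kappa d$ is a prefix of $z$ form a \emph{chain of direction $d$}. There are $E^H$ chains of each direction, counted by their index $z$. The class $\kappa$ lies in $\ell_\kappa=E^{H-1-|\kappa|}$ of them, and $\sum_\kappa\ell_\kappa=HE^{H-1}$. If $\kappa$ and a longer class $\kappa'$ share a chain of direction $d$, then
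\begin{equation}\label{eq:chain}
\text{all depths of $\kappa'$ lie }
\begin{cases}\text{between $x_{d-1}(\kappa)$ and $x_d(\kappa)$}&\text{if }d\le e\\ \text{beyond $x_e(\kappa)$}&\text{if }d>e.\end{cases}
\end{equation}

\paragraph{The Tree.} Our ordered tree has its root at depth 1 and its leaves at depth $D+1$. A node at depth $x$ has $b_x$ children and $W_x$ leaves below it, where
\[
W_{D+1}=1,\qquad b_x=A_{i-1}^{(6c)}(\beta E^HW_{x+1}),\qquad W_x=b_xW_{x+1}.
\]

\paragraph{Components.} We use the following level-$i$ sequences from Lemma~\ref{lem:reg}. If $e=0$, let $P_0$ have order $s$ and no open end. If $e>0$, let $P_0$ have order $s$ and both ends open. For $1\le u<e$, let $P_u^+$ and $P_u^-$ have order $s-u$, with the last and the first position open, respectively. Let $P_e^\pm$ have order 2 and no open end.

Fix a class $\kappa$, and abbreviate $x_u=x_u(\kappa)$ and $\ell=\ell_\kappa$. To \emph{plant} $P_0$ (when $u=0$) or $P_u^\pm$ at a node of depth $x_u$, take it with $b_{x_u}$ blocks and $(2k)^u\ell W_{x_u}$ symbols. Assign its blocks to the children of the node, in order. Each block has at most $(2k)^{u+1}\ell W_{x_u+1}$ symbols, and is handled as follows.
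\begin{itemize}
\item A block that is not open is dealt out, in order, to the leaves below its child. Each leaf receives at most $\beta\ell$ symbols.
\item For an open last block, plant $P_{u+1}^+$ at every node of depth $x_{u+1}$ in the subtree of its child. The resulting sequences have order $s-u-1$ and a total of $(2k)^{u+1}\ell W_{x_u+1}$ symbols. Delete the surplus symbols and substitute their concatenation for the block, using Lemma~\ref{lem:sub}(1). Open first blocks are treated likewise with $P_{u+1}^-$.
\end{itemize}

For every class, plant $P_0$ at every node of depth $x_0$, each time with fresh symbols. We call the results \emph{components}. Read along the leaves, a component is a $k$-regular sequence of order $s$. The paths from the root to the occurrences of one symbol branch only at the depths of its class, and only at nodes on the paths to its first and last occurrences. The occurrences of one class at one leaf come from a single block, so they have a common position.

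\paragraph{Blocks.} For $1\le u\le e$, designate the first position contributed by $P_u^+$ and the last one contributed by $P_u^-$. These are $k+1-K_{s-u,i}$ and $K_{s-u,i}$, and we give both of them direction $u$. This designates $2e=F_{s,i}$ distinct interior positions. All other positions get direction $E$.

At each leaf, create $\beta$ blocks for each position and each chain of that position's direction, in any fixed order. If class $\kappa$ has occurrences of position $p$ at this leaf, there are at most $\beta\ell_\kappa$ of them. There are exactly $\beta\ell_\kappa$ blocks of position $p$ whose chains contain $\kappa$. Put the occurrences into distinct such blocks, preserving their order.

When $s=3$ we make one change. Blocks of $P_0$ at interior positions are not dealt out. Each is kept intact and placed just before the leaves of its child, ahead of any such blocks from deeper nodes. There are at most $2W_1$ of these blocks.

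\begin{proof}[Proof of Theorem~\ref{thm:constr}(a)]
\emph{Order.} Components of the same class occupy disjoint subtrees, so consider symbols $a,b$ of different classes. Name them so that the class of $a$ has no depth in the range $[y_0,y_e]$ of the depths of $b$'s class. Let $v$ be the node at depth $y_0$ where the component of $b$ is planted. The occurrences of $a$ below $v$ all lie below one node of depth $y_e+1$, under which $b$ occurs at most once. The projection onto $\{a,b\}$ therefore has the form
\[
a^*\,[\,b^*a^*b^*a^*b^*\,]\,a^*,
\]
with the brackets marking the subtree of $v$. If $a$ occurs on both sides of this subtree, it does not branch inside it. It then occurs there at most once, and there are at most five runs. Otherwise there are at most six runs. This suffices for $s\ge5$.

If $e=0$, we may take $a$ to have the smaller depth. It then occurs at most once in the brackets, which gives five runs. If $s=3$, such an occurrence is the first or last one of $a$, which gives four.

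\emph{Blocks.} The symbols of a block at a leaf belong to distinct classes of one chain. Let $a,b$ be two of them, with depths $(x_u)$ and $(y_u)$, where $a$ has the shorter class. If the direction exceeds $e$, then by (\ref{eq:chain}) $a$ occurs only once below $v$. Hence the block is nested.

Suppose instead that the position is the first one contributed by $P_u^+$. By (\ref{eq:chain}), $x_{u-1}<y_0$ and $y_u<x_u$. The earlier occurrences of $a$ leave the path to our leaf at depths at most $x_{u-1}$, and those of $b$ at depths at least $y_0$. The later occurrences of $a$ all leave it at depth $x_u$, and those of $b$ at depth $y_u$. On each side of the block, then, the leaves containing $a$ strictly precede those containing $b$. Hence the block is parallel. The case of $P_u^-$ is the mirror image.

\emph{Size.} There are $HE^{H-1}W_1$ symbols and at most $2k\beta E^HW_1$ blocks, so the density is at least $h$. The numbers $Y_x=\beta E^HW_x$ satisfy $Y_x\le A_{i-1}^{(6c+1)}(Y_{x+1})$. The number of symbols is at most
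\[
Y_1^2\le A_{i-1}^{((6c+1)D+1)}(\beta E^H)\le A_i^{(2)}\bigl(2^{\poly(h)}\bigr)\le A_i^{(4)}(h),
\]
because $k\le h$ and $h_0$ is large.
\end{proof}

\subsection{Perm-Free Sequences}\label{sec:perm}

For $r\ge3$ and $s\le4$ the coefficients are the same as for $r=2$, and we use the DS sequences just built. For $s\ge5$ we need a stronger inductive hypothesis. As in~\cite{Pet15b}, it concerns triples of symbols in a linearly ordered alphabet.

\begin{definition}
Let $p,q\in\{1,2,3\}$ satisfy $|p-q|=s\bmod2$. A sequence over an ordered alphabet has \emph{type $(s,p,q)$} if the following holds for all symbols $a_1<a_2<a_3$. The projection onto them can be cut into $s+1$ possibly empty pieces, each missing one of the three, with the first piece missing $a_p$ and the last missing $a_q$.
\end{definition}

Such a sequence avoids $\Perm_{r,s+1}$ for every $r\ge3$, since each of the $s+1$ permutations would have to straddle its own cut.

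A DS sequence of order $s$ can be given any type $(s,p,q)$. Indeed, if symbols are ordered by first appearance, a pair $a<b$ yields $s+1$ pieces missing $b,a,b,\ldots$ in turn. This order and its reverse cover all types.

For $s\ge5$, a triple whose projection splits into four pieces, each missing a symbol, satisfies the condition for every type: just add empty pieces. In particular, concatenating disjoint copies preserves types for $s\ge5$. For $s\le4$ we concatenate DS sequences first and order the alphabet afterward.

Fix a type $(s,p,q)$ with $s\ge5$. Call a blocked sequence \emph{safe} if, whatever is substituted for its blocks, every triple not contained in one block satisfies the condition for this type.

A \emph{stack} is a blocked sequence whose alphabet is divided into components as follows. Each component has a depth and a \emph{span}, which is an interval of blocks containing all its occurrences. No block has two symbols of one component. If two spans meet, then one component is strictly deeper, its span lies inside the other span, and each symbol of the shallower component occurs at most once in the smaller span. The blocks of a stack are nested, with symbols listed by increasing depth.

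\begin{lemma}\label{lem:stack}
A stack whose components have type $(s,p,q)$, where $s\ge5$, is safe.
\end{lemma}

\begin{proof}
For a triple within one component, substitution only lengthens runs. Consider any other triple $\{a,b,z\}$ not contained in one block, with $z$ deepest.

Suppose first that, after possibly exchanging $a$ and $b$, the span of $b$ contains that of $z$ and holds at most one occurrence of $a$. Cut at the ends of this span and around the block in it containing $a$, if there is one. That block misses $b$ or $z$. We obtain at most five pieces, each missing a symbol, and the two outer pieces miss both $b$ and $z$. Add an empty piece at each end where the type requires $a$ to be missing. This gives at most seven pieces. When $s=5$ it gives at most six, because $p\ne q$.

Otherwise neither $a$ nor $b$ is in the component of $z$, so each occurs at most once in its span. They do not occur there in the same block, since we could then take $b$ to be the deeper of the two and be in the first case. Cutting at the ends of the span and between these two occurrences gives at most four pieces, each missing a symbol.
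\end{proof}

A nested block is \emph{increasing} if its listing has $a_1<\cdots<a_g$, and \emph{decreasing} in the opposite case. Choose types for the substituted sequences as follows:
\[
\text{first position: }(s-1,p,q\pm1),\qquad\text{last position: }(s-1,p\pm1,q),
\]
\[
\text{interior positions: }(s-2,p\pm1,q\pm1)\text{ with equal signs}.
\]
In each case some choice of sign gives a legal type. We require the blocks to be increasing where the sign is $-$, and decreasing where it is $+$.

Substitution with order-preserving naming now turns a safe sequence into one of type $(s,p,q)$. To see this, consider three symbols of an increasing block. Unless the block is at the first position, cut the left context $a_1^*a_2^*a_3^*$ just before $a_p^*$. The first portion misses $a_p$. The second misses $a_{p-1}$, so it can join the first piece of the substituted sequence. The right context and decreasing blocks are symmetric. Each context thus costs one piece, for a total of $s+1$.

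\begin{lemma}\label{lem:perm}
For $r\ge3$, Theorem~\ref{thm:constr}(b) and Lemma~\ref{lem:reg} (without open ends) hold for every prescribed type.
\end{lemma}

\begin{proof}
Repeat the induction. For $s\ge5$, a template is now a safe $K_{s,i}$-regular sequence with nested blocks, oriented as just described. The proof of (b) is unchanged.

The grid is safe, since a triple in no single row or column splits into two pieces in each half. Ordering its entries $(x,y)$ lexicographically by $(\pm x,\pm y)$ gives any pair of orientations.

For $i\ge1$, use the shuffle with $e=0$ and $E=2$. It produces a stack, which is safe by Lemma~\ref{lem:stack}. Order the alphabet by class, keeping the order inside each component, so that classes with prefix $\kappa1$ precede $\kappa$ and those with prefix $\kappa2$ follow it. Blocks of direction 1 are then decreasing and blocks of direction 2 are increasing. Give each position the direction it needs.
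\end{proof}

The lower bound in Theorem~\ref{thm:threshold} follows from Lemmas~\ref{lem:reg} and~\ref{lem:perm}. For large $m$ we may take $g=m^{\Omega(1)}$ if $i=1$, and $g=A_i(\alpha_i(m)-1-6c)\ge2^{\alpha_i(m)-O(1)}$ if $i\ge2$.

\subsection{Short Nested Blocks}

Theorem~\ref{thm:constr} requires $h\ge h_i$. One application of the classical shuffle gives short nested blocks without this restriction.

\begin{lemma}\label{lem:last}
There is a constant $C$ such that, for $s\ge4$, $i\ge2$, and $h\ge1$, there is a stack $R$ with $\|R\|\le A_i(Ch)$, with $|R|\ge K_{s,i}\|R\|/2$, and with all blocks of length $h$. If $r=2$ or $s=4$, it avoids alternations of length $s+2$. Otherwise it is safe for any prescribed type, and all its blocks have one prescribed orientation.
\end{lemma}

\begin{proof}
Take a sequence from Theorem~\ref{thm:constr}(b) or Lemma~\ref{lem:perm} with density $\max\{2g,h_i\}$. Cut its blocks into blocks of length exactly $g$ and discard the remainders. The result $Q_g$ has at least $K_{s,i}/2$ occurrences per symbol on average.

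Let $R_0$ be one empty block. If $R_l$ has $g$ blocks, form $R_{l+1}$ as follows. Replace each block of $Q_g$ by a fresh copy of $R_l$, and append the $x$th symbol of that block to the $x$th block of the copy. Then $R=R_h$ is a stack whose components are copies of the sequences $Q_g$. Symbols of different components form at most five runs. Safety follows from Lemma~\ref{lem:stack}, and ordering the components by increasing or decreasing depth gives either orientation.

The number of blocks grows in one step from $g$ to $|Q_g|\le A_{i-1}^{(6c)}(\max\{g,h_i\})$. Since $h_i\le A_i(O(1))$ for $i\ge2$, we get $\|R\|\le A_i(6ch+O(1))$.
\end{proof}

\section{Sequence Transformations and Decompositions}\label{sec:basic}

\subsection{Sparse Versus Blocked Sequences}

\begin{lemma}\label{lem:sparse}
A blocked sequence can be made $r$-sparse by deleting at most $r-1$ occurrences per block. Conversely, for each constant $b$, an $r$-sparse sequence $S$ of double order $s$ has a subsequence made of $m$ blocks of length $b$, where $|S|=O(m+1)$.
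\end{lemma}

\begin{proof}
For the first claim, scan from the left and drop any occurrence equal to one of the last $r-1$ retained. For the second, every stretch of $\lceil b\Gamma_s(b)\rceil$ occurrences has at least $b$ distinct symbols.
\end{proof}

\subsection{Shapes and Feathers}

Number the blocks by consecutive nonnegative integers, starting at 0 unless stated otherwise. The \emph{shape} of a symbol is the set of numbers of the blocks containing it. An element of a shape is \emph{interior} if it is neither the least nor the greatest. If $x$ is interior to both $U$ and $V$, write
\[
U\to_xV\qquad\text{if}\qquad\max U_{<x}\le\min V\ \text{ and }\ \max U\le\min V_{>x},
\]
where $U_{<x}=\{y\in U:y<x\}$, and so on. This is a weak form of the relation between two symbols of a parallel block.

A \emph{dyadic interval} is a set of integers $[y2^l,(y+1)2^l)$. An element $x\in U$ is a \emph{right feather} if $U_{\ge x}=U\cap I$ for some dyadic interval $I$, and a \emph{left feather} if the same holds for $U_{\le x}$. A \emph{feather} is an element of either kind. The extreme elements are feathers. The next lemma is a version of Pettie's nesting lemma~\cite{Pet15a}.

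\begin{lemma}\label{lem:feather}
If $U\to_xV$ then $x$ is a feather of $U$ or of $V$.
\end{lemma}

\begin{proof}
Let $I$ and $J$ be the smallest dyadic intervals containing $\{x,\max U\}$ and $\{\min V,x\}$, respectively. They differ, since $x$ is in the left half of $I$ and the right half of $J$. If $I\subsetneq J$, then $\min V$ lies to the left of $I$, and hence so does $U_{<x}$. Thus $x$ is a right feather of $U$. The case $J\subsetneq I$ is symmetric.
\end{proof}

\subsection{Sequence Decomposition}

Cut $S$ into consecutively numbered intervals. A \emph{visit} is a symbol together with an interval in which it occurs. It is a \emph{middle} visit if the symbol also occurs in an earlier and in a later interval. A \emph{contraction} of $S$ keeps one occurrence from each visit, so that each interval becomes a block.

\begin{lemma}\label{lem:plain}
Let $S$ have order $s\ge3$ and consider interval $x$.
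\begin{enumerate}
\item Its projection onto the symbols that occur later has order $s-1$. The same holds for the symbols that occur earlier.
\item Its projection onto the middle visits has order $s-2$.
\item If $s$ is exceptional, its projection onto a set of middle visits has order $s-3$, provided that no two of their shapes in the contraction are related by $\to_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
For parts 1 and 2, extend an alternation or a formation by occurrences outside the interval. For part 3, suppose the interval contains $ba\cdots ba$, of even length $s-1$. Since $\to_x$ fails from the shape of $a$ to that of $b$, on one side of $x$ an interval containing $b$ strictly precedes one containing $a$. This adds two terms to the alternation, and the other side adds one. The total is $s+2$, a contradiction.
\end{proof}

The \emph{core} of a visit consists of its occurrences other than the first and last. A visit is \emph{heavy} if its core is nonempty. A \emph{heavy contraction} keeps one occurrence from each nonempty core.

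\begin{lemma}\label{lem:core}
Let $S$ have double order $s\ge3$. Then its heavy contraction has order $s$. Parts 1 and 2 of Lemma~\ref{lem:plain} hold for the cores, with double order in place of order. If $s$ is exceptional, then in each interval the cores of the visits that are not feathers in the heavy contraction have double order $s-3$.
\end{lemma}

\begin{proof}
An alternation in the heavy contraction uses at most two occurrences of any block. Double the earlier one with the first occurrence of its visit, and the later one with the last occurrence of its visit. A lone occurrence is doubled either way. Similarly, a block meets at most two permutations of a formation, and we double the earlier one to the left and the later one to the right. This proves the first claim.

The undoubled ends of a pattern in the cores can be doubled using first and last occurrences of the visits. The pattern then extends as in Lemma~\ref{lem:plain}. For the last claim, non-feathers are interior, and Lemma~\ref{lem:feather} shows that $\to_x$ fails in the heavy contraction. The two additional visits on one side are therefore heavy, and they supply $bb\,aa$.
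\end{proof}

\section{Upper Bounds on Multiplicities}\label{sec:exact}

We define a family of \emph{tame} shapes. We show that they have at most $K_{s,i}$ elements and that few symbols have any other shape.

\subsection{Cells and Colors}

Let $w_{1,l}=2^l$, and $w_{i,l}=A_i(l)^c$ for $i\ge2$. An \emph{$i$-cell of height $l$} is a dyadic interval of length $w_{i,l}$. At level $i$, the \emph{height} of a shape $U$ is the least height $l$ of an $i$-cell containing it. If $|U|\ge2$, the cells of height $l-1$ divide $U$ into nonempty \emph{parts}: a first, a last, and possibly some middle parts. They correspond to the elements of
\[
U'=\{\lfloor x/w_{i,l-1}\rfloor:x\in U\}.
\]
At level 1 there are no middle parts.

\begin{definition}
Let $x$ be an interior element of $U$, lying in the part $P$. Its \emph{level-$i$ color} is defined as follows.
\begin{itemize}
\item If $P$ is last, then $x$ is uncolored when $U_{\ge x}=U\cap I$ for some $i$-cell $I$, and has color $(i,1)$ otherwise.
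\item If $P$ is first, the symmetric rule applies, with color $(i,2)$.
\item If $P$ is a middle part and $|P|\ge2$, then $x$ has color $(i,3)$ when $x=\min P$, and $(i,4)$ otherwise.
\item If $P=\{x\}$ is a middle part, then $x$ takes the level-$(i-1)$ color of the corresponding element of $U'$. It is uncolored if that element is.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:color}
If $x$ is colored in both $U$ and $V$, with the same level-$i$ color, then $U\to_xV$ fails.
\end{lemma}

\begin{proof}
Assume $U\to_xV$. Suppose the color is $(i,1)$, and let $I$ be the cell that defines the last part of $V$. It contains $x$ and $\max V\ge\max U$, but not $\min V\ge\max U_{<x}$. Hence $U\cap I=U_{\ge x}$, and $x$ is uncolored in $U$, a contradiction. Color $(i,2)$ is symmetric.

Otherwise $x$ lies in middle parts of both shapes, defined by a cell $I$ for $U$ and a cell $J$ for $V$. If $V$ had the smaller height, then $V\subseteq I$, contradicting $\max U\le\max V$. If $U$ had the smaller height, then $U\subseteq J$, contradicting $\min U\le\min V$. So $I=J$.

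Now $U_{<x}$ lies to the left of $I$, because $\min V$ does. This excludes color $(i,4)$. Likewise $V_{>x}$ lies to the right of $I$, which excludes $(i,3)$. Both parts are therefore singletons. Then $U'\to_{x'}V'$ at the corresponding element $x'$, contradicting the lemma at level $i-1$.
\end{proof}

\subsection{Tame Shapes}

\begin{definition}
Let $i\ge1$. For $s\le2$, a shape $U$ is \emph{$(s,i)$-tame} if $|U|\le s$. For $s\ge3$, it is $(s,i)$-tame if $|U|=1$ or all of the following hold at level $i$.
\begin{enumerate}
\item Either $i=1$ or $U'$ is $(s,i-1)$-tame.
\item The first and last parts are $(s-1,i)$-tame, and the middle parts are $(s-2,i)$-tame.
\item If $s$ is exceptional, each middle part whose element of $U'$ is colored at level $i-1$ is $(s-3,i)$-tame.
\end{enumerate}
\end{definition}

An uncolored element can be expanded by a larger factor at the next level, or it can stay a singleton and remain uncolored. The weight $\theta$ in the next proof shows that waiting never helps.

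\begin{lemma}\label{lem:size}
Every $(s,i)$-tame shape has at most $K_{s,i}$ elements.
\end{lemma}

\begin{proof}
We use induction on $(s,i)$. Non-exceptional orders are immediate from (\ref{eq:K}). For exceptional $s$, let $\phi_i(U)$ count the uncolored interior elements at level $i$. We prove the stronger claim
\begin{equation}\label{eq:weight}
|U|+\theta\,\phi_i(U)\le K_{s,i}+\theta(2s-4)\qquad\text{for }0\le\theta\le K_{s-2,i}-1.
\end{equation}
Assume $|U|\ge2$, and let $P$ be the last part. The sets $P\cap I$, for $i$-cells $I$ containing $\max P$, are $P$, the last part of $P$, the last part of that, and so on. They are tame of orders $s-1,s-2,\ldots$, so at most $s-2$ of them have two or more elements. Each uncolored interior element of $U$ in $P$ is the minimum of such a set. The first part is symmetric. The two end parts thus contribute at most $2K_{s-1,i}+\theta(2s-4)$ to the left side of (\ref{eq:weight}). This settles $i=1$.

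Let $i\ge2$. A middle part over a colored element of $U'$ is entirely colored, so it contributes at most $K_{s-3,i}$. A middle part over an uncolored element is either entirely colored or a singleton of weight $1+\theta$. In both cases it contributes at most $K_{s-2,i}$.

Put $\theta'=K_{s-2,i}/K_{s-3,i}-1$, which lies in $[0,K_{s-2,i-1}-1]$ by Lemma~\ref{lem:K}. By (\ref{eq:weight}) at level $i-1$, the middle parts contribute at most
\begin{align*}
K_{s-3,i}\bigl(|U'|-2+\theta'\phi_{i-1}(U')\bigr)
&\le K_{s-3,i}\bigl(K_{s,i-1}-2+\theta'(2s-4)\bigr)\\
&=(2s-4)K_{s-2,i}+(K_{s,i-1}-2s+2)K_{s-3,i}.
\end{align*}
Adding the end parts and using (\ref{eq:K}) gives (\ref{eq:weight}).
\end{proof}

\begin{lemma}\label{lem:wild}
Let $i,j\ge1$. Suppose the blocks of an order-$s$ sequence are numbered by a dyadic interval of length $m\le A_i(j)^c$. Then at most $\poly(i)j^sm$ symbols have shapes that are not $(s,i)$-tame.
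\end{lemma}

\begin{proof}
We prove a bound $E_{s,i}j^sm$ by induction on $(s,i)$, with $E_{s,i}$ nondecreasing in $s$. At order 1, fewer than $r$ symbols occur on both sides of any block boundary. At order 2, fewer than $r$ symbols have an interior occurrence in any block. So we take $E_{1,i}=E_{2,i}=r$.

Let $s\ge3$ and $i\ge2$. A shape that is not tame has some height $1\le l\le j$. Fix a cell $J$ of height $l$, containing $m_J$ of our blocks, and restrict to the symbols of height $l$ in $J$. If there are any, cut $J$ into cells of length $w^c$, where $w=A_i(l-1)$. The contraction has $m_J/w^c\le A_{i-1}(w)^c$ blocks. Condition 1 of tameness therefore fails for at most $E_{s,i-1}w^sm_J/w^c\le E_{s,i-1}m_J$ symbols.

In each of the smaller cells, consider the first visits, the last visits, the middle visits, and, for exceptional $s$, the middle visits of each color. These are at most $4i+3$ groups. By Lemmas~\ref{lem:plain} and~\ref{lem:color}, each group has the order specified in condition 2 or 3. So these conditions fail for at most $(4i+3)E_{s-1,i}j^{s-1}m_J$ symbols. Summing over $J$ and $l$, we may take
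\[
E_{s,i}=E_{s,i-1}+(4i+3)E_{s-1,i}.
\]
For $i=1$ there are at most $cj$ heights and only end parts, so $E_{s,1}=2cE_{s-1,1}$ works. These coefficients are polynomial in $i$.
\end{proof}

After padding $m$ to a power of two, Lemmas~\ref{lem:size} and~\ref{lem:wild} complete the proof of Theorem~\ref{thm:threshold}. They also bound lengths, and they recover Pettie's polynomial bound on feathers~\cite{Pet15a} in the form we need.

\begin{corollary}\label{cor:plain}
An order-$s$ sequence with $n$ symbols and $m\le A_i(j)^c$ blocks has length at most $K_{s,i}(n+\poly(i)j^sm)$. For every integer $p\ge0$, its total number of feathers is at most
\[
2pn+\poly(i)\bigl(n+j^s\lceil m/2^p\rceil\bigr).
\]
\end{corollary}

\begin{proof}
Divide the occurrences of each symbol into consecutive groups of $K_{s,i}+1$, discarding at most $K_{s,i}$ of them. Give each group its own name. This preserves order $s$, since two groups of one symbol do not interleave. No group is tame, so Lemma~\ref{lem:wild} gives the first bound.

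Call a shape \emph{geometric} if all its elements are right feathers. Any set of right feathers of a shape is geometric. Partition the nonnegative integers into dyadic intervals of length $2^p$. A geometric shape has at most one element in each of them, except in the last one it meets, where it has at most $p+1$. Its contraction is again geometric.

In particular, all parts of a geometric shape except the last are singletons. By induction and Pascal's identity, a geometric $(s,i)$-tame shape has at most $\binom{s+i}{s}$ elements. Now keep only the right feathers of the sequence and contract intervals of $2^p$ blocks, losing at most $pn$ occurrences. Repeat the first argument with groups of size $\binom{s+i}{s}+1$. Left feathers are symmetric.
\end{proof}

\section{Upper Bounds on Doubled Patterns}\label{sec:double}

The next theorem gives up a constant factor in the coefficient of $n$. In return it covers doubled patterns, and its coefficient of $m$ does not depend on $i$.

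\begin{theorem}\label{thm:uniform}
For $i,j\ge1$, a sequence of double order $s$ with $n$ symbols and $m\le A_i(j)^c$ blocks has length $O(K_{s,i}n+j^sm)$.
\end{theorem}

\begin{proof}
For $s\le2$ this is in Theorem~\ref{thm:old}. For $s=3$ note that $m\le A_i(cj)$. If $n\ge cjm$, then $\alpha(n,m)\le i$. Otherwise $n\alpha(n,m)\le n(i+cj)\le in+c^2j^2m$. So Theorem~\ref{thm:old} covers this case too.

Let $s\ge4$ and assume the theorem at smaller orders. Call $S$ \emph{spaced} if it is a subsequence of a sequence $S^+$ of double order $s$ that has a further copy of each symbol between any two of its occurrences in $S$. Subsequences of spaced sequences are spaced. As in~\cite{Pet15b}, keeping every other occurrence of each symbol loses at most a factor two. We may therefore assume that $S$ is spaced and that $m$ is a power of two. We prove
\begin{equation}\label{eq:spaced}
|S|\le D_in+Cj^sm,\qquad D_i=C\sum_{l=1}^iK_{s,l},
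\end{equation}
by induction on $i$, for a large constant $C$. This suffices, since $D_i\le2CK_{s,i}$ by Lemma~\ref{lem:K}. The hidden constants below do not depend on $C$.

For $i=1$, group the symbols that occur more than once by the smallest dyadic interval containing their shape. Each makes two visits to the halves of this interval, and the cores in each half have double order $s-1$. There are at most $cj$ heights, so $|S|=O(n+cj\cdot j^{s-1}m)$.

For $i\ge2$, put $v_0=2^{2^i}$ and $v_l=A_{i-1}(v_{l-1})$, so that $v_j\ge A_i(j)$. Assign each symbol to the smallest dyadic interval $J$ that contains its shape and has length $v_l^c$ for some $0\le l\le j$. Let $S_J$ be the projection onto the $n_J$ symbols assigned to $J$, and let $m_J$ be the number of blocks of $S$ in $J$.

If $l=0$, divide the symbols into at most $n_J/m_J+1$ groups of size at most $m_J$. Applying Lemma~\ref{lem:sparse} to each group gives
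\[
|S_J|\le(\Gamma_s(v_0^c)+r)n_J+rm_J=O(in_J+m_J).
\]
Here we used the crude bound $\Gamma_s(x)=O(\log\log x)$, which follows from Theorem~\ref{thm:old}.

If $l\ge1$ and $n_J>0$, put $w=v_{l-1}$ and cut $S_J$ into $M=m_J/w^c\le A_{i-1}(w)^c$ intervals of $w^c$ blocks. Note that
\[
w^sM\le m_J/w,\qquad\text{and hence}\qquad 2^{\poly(i)}w^sM=O(m_J),
\]
because $w\ge2^{2^i}$. The length of $S_J$ is the sum of three quantities.
\begin{itemize}
\item \emph{The number of visits.} The contraction is spaced, so (\ref{eq:spaced}) at level $i-1$ bounds this by $D_{i-1}n_J+Cm_J/w$.
\item \emph{The number of visits with at least two occurrences.} These are heavy in the projection of $S^+$ onto the same symbols, cut at corresponding places. By Lemma~\ref{lem:core} and Corollary~\ref{cor:plain}, there are at most $K_{s,i-1}n_J+O(m_J)$ of them.
\item \emph{The total length of the cores.} Apply Lemma~\ref{lem:core} to $S_J$. The cores of the $n_J$ first visits, and of the $n_J$ last visits, have double order $s-1$. If $s$ is exceptional, at most $\poly(i)n_J+O(m_J/K_{s,i})$ middle visits are feathers in the heavy contraction, and their cores have double order $s-2$. The other heavy middle visits number at most $K_{s,i-1}n_J+O(m_J/K_{s,i})$, and their cores have double order $s'$. Both counts come from Corollary~\ref{cor:plain} at level $i-1$.

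Apply the theorem at smaller orders to these at most four groups in each interval. By Lemma~\ref{lem:K}, $K_{s-1,i}$ and $K_{s,i-1}K_{s',i}$ are $O(K_{s,i})$, and so is $\poly(i)K_{s-2,i}$. The cores therefore have total length $O(K_{s,i}n_J+j^{s-1}m_J)$.
\end{itemize}
Summing over $J$ and using $\sum_l1/v_l\le1/2$, we obtain
\[
|S|\le(D_{i-1}+O(K_{s,i}))n+(C/2+O(j^s))m.
\]
This implies (\ref{eq:spaced}) when $C$ is large enough.
\end{proof}

\section{Interpolating Between the Rows}\label{sec:final}

\subsection{The Upper Bound}

\begin{lemma}\label{lem:step}
Let $s\ge4$. For every positive integer $b$ there is a $b'$ such that, for all $i\ge1$ and $2\le j\le A_{i+1}(s)$,
\[
\Gamma_s(A_i(j)^b)\le b'\bigl(K_{s,i}\,\Gamma_{s'}(j^{b'})+\Gamma_s(j^{b'})\bigr).
\]
\end{lemma}

\begin{proof}
Constants in this proof may depend on $b$. By Lemma~\ref{lem:sparse}, it suffices to bound $m/n$ for a sequence of double order $s$ with $n\le A_i(j)^b$ symbols and $m$ blocks of length $4r$. The restriction on $j$ gives $\alpha(n)\le i+O(1)$. By Theorem~\ref{thm:old},
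\[
m\le n2^{\poly(i)},\qquad m=O(n^2),\qquad m\le A_i(O(j)),\qquad m\le A_{i+1}(O(1)).
\]
Cut the sequence into $\lceil m/L\rceil$ intervals of at most $L=j^y$ blocks, where $y$ is a constant to be chosen. Divide the visits into three groups.
\begin{enumerate}
\item The visits that are not middle visits. There are at most $2n$, and their cores have double order $s$.
\item If $s$ is exceptional, the middle visits that are feathers in the heavy contraction. There are at most $\poly(i)n$, by Corollary~\ref{cor:plain} at level $i+1$, with $p=\poly(i)$ chosen so that $2^p\ge m/n$. In each interval their cores have double order $s-2$.
\item The remaining middle visits. In each interval their cores have double order $s'$. There are none if $m\le L$. Otherwise there are $O(K_{s,i}n+j^sm/L)$, by Theorem~\ref{thm:uniform} applied to the contraction.
\end{enumerate}
Suppose a group has $\nu\le\min\{n,4rL\}$ visits in some interval, with cores of double order $u$. By Lemma~\ref{lem:sparse}, it accounts there for at most $(\Gamma_u(\nu)+2)\nu$ occurrences, plus $r$ per block. For exceptional $s$, Theorem~\ref{thm:old} and Lemma~\ref{lem:K} give
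\[
\poly(i)\,\Gamma_{s-2}(n)\le2^{O(i^{t-1}\log2i)}=O(K_{s,i}).
\]
Consequently
\[
4rm\le3rm+O\Bigl(n\,\Gamma_s(4rL)+\bigl(K_{s,i}n+j^sm/L\bigr)\Gamma_{s'}(4rL)\Bigr),
\]
with a hidden constant independent of $y$. Since $\Gamma_{s'}(4rL)=O(\sqrt L)$ and $j\ge2$, the term involving $j^sm/L$ is at most $m$ once $y$ is large. Moving it to the left side proves the lemma.
\end{proof}

\begin{lemma}\label{lem:upper}
For every fixed $b$, $\Gamma_s(n^b)=O(G_s(n))$.
\end{lemma}

\begin{proof}
We use induction on $s$. Theorem~\ref{thm:old} covers $s\le3$. For $s\ge4$ and large $n$, take $i$ as in (\ref{eq:G}), so that $n\le A_{i+1}(s)$. Put $j_1=\alpha_i(n)$ and $j_{l+1}=\max\{2,\alpha_i(j_l)\}$. This sequence is nonincreasing, and $j_l\le A_{i+1}(s-l)$ for $l\le s-1$. In particular $j_{s-1}=2$.

Apply Lemma~\ref{lem:step} with $j_1,\ldots,j_{s-1}$ in turn, each time to the remaining $\Gamma_s$ term. This gives
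\[
\Gamma_s(n^b)=O\bigl(K_{s,i}\,\Gamma_{s'}(j_1^{O(1)})\bigr)=O\bigl(K_{s,i}\,G_{s'}(j_1)\bigr)=O(G_s(n)).\qedhere
\]
\end{proof}

\subsection{The Lower Bound}

\begin{lemma}\label{lem:lower}
For $n\ge2r$ there is an order-$s$ sequence with at most $n$ symbols, made of blocks of length $2r$, whose length is $\Omega(nG_s(n))$. If $r\ge3$, it can be taken to avoid alternations of length $s+2$ when $s\le4$, and to have any prescribed type.
\end{lemma}

\begin{proof}
We use induction on $s$. A single block handles bounded $n$. The cases $s\le2$ are trivial. The case $s=3$ follows from $\lambda_3(n)=\Omega(n\alpha(n))$ and Lemma~\ref{lem:sparse} for 2-sparse sequences.

Let $s\ge4$. By the inductive hypothesis and Lemma~\ref{lem:sparse}, $G_{s'}=O(\Gamma_{s'})$. Together with Lemma~\ref{lem:upper}, this gives
\begin{equation}\label{eq:regular}
G_{s'}(x)=O(G_{s'}(h))\qquad\text{whenever }x\le h^2.
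\end{equation}

Suppose $l\ge2$, $h\ge2r$, and $A_l(Ch)\le n$, with $C$ as in Lemma~\ref{lem:last}. Take the stack of that lemma at level $l$, and substitute for every block the order-$s'$ sequence given by induction for $h$ symbols. If this sequence uses fewer than $h$ symbols, pad it with new ones and delete the padding after the substitution.

When $r=2$ or $s=4$, Lemma~\ref{lem:sub}(2) shows that the result avoids alternations of length $s+2$. Otherwise we apply the rule for interior positions from Section~\ref{sec:perm} to all blocks, and obtain the prescribed type. Concatenating as many disjoint copies as $n$ symbols allow gives length
\begin{equation}\label{eq:len}
\Omega\bigl(n\,K_{s,l}\,G_{s'}(h)\bigr).
\end{equation}

Now take $i$ as in (\ref{eq:G}), which we may assume is large, and let $j=\alpha_i(n)$. If $j$ exceeds a suitable constant, choose $l=i$ and $h=\lceil\sqrt j\,\rceil$. Then $A_i(Ch)\le A_i(j-1)<n$, and (\ref{eq:regular}) shows that (\ref{eq:len}) is $\Omega(nG_s(n))$.

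Otherwise $G_s(n)=O(K_{s,i})$. Choose $l=i-1$ and $h=2rA_i(s')$. For large $i$ we have $Ch\le A_i(s'+1)$, so $A_{i-1}(Ch)\le A_i(s'+2)\le n$. The order $s'$ is never exceptional, so the definition of $G_{s'}$ gives $G_{s'}(A_i(s'))=\Omega(K_{s',i})$. By (\ref{eq:regular}) and Lemma~\ref{lem:K}, the length (\ref{eq:len}) is $\Omega(nK_{s,i-1}K_{s',i})=\Omega(nK_{s,i})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:sparse}, the sequences of Lemma~\ref{lem:lower} keep at least half their length when made $r$-sparse. This gives the lower bounds for the undoubled patterns. Lemma~\ref{lem:upper} gives the upper bounds for the doubled patterns, whose extremal functions are at least as large. Finally, $\lambda_s\le\Lambda_{2,s}\le\Lambda_{2,s}^{\dbl}=O(\lambda_s^{\dbl})$ by Theorem~\ref{thm:old}.
\end{proof}

\section{Conclusions}\label{sec:concl}

Theorem~\ref{thm:main} gives the order of magnitude of all four families for every fixed $r$ and $s$. It does not give their leading constants, and we have not tracked the dependence on $r$ and $s$. Lemma~\ref{lem:K}(3) suggests asking whether $\lambda_s(n)/\lambda_{s-1}(n)\sim2\alpha(n)$ for odd $s\ge5$. Our proofs also use the fact that alternations and formations lose order at first, middle, and last visits. They do not settle whether doubling an \emph{arbitrary} forbidden sequence changes its extremal function by only a constant factor; see~\cite{Pet15b}.

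\appendix
\section{Proof of Lemma~\ref{lem:K}}\label{app}

We have $K_{s,1}=2^{s-1}\ge2s-2$. By induction, the coefficients in (\ref{eq:K}) are therefore nonnegative, and $K_{s,i}$ is a sum of $K_{s,i-1}$ terms. Each term lies between $K_{s',i}$ and $K_{s-1,i}$, and two of them equal $K_{s-1,i}$. This proves the inequalities stated for $s\ge3$. It also gives $K_{s,i}\ge K_{s,i-1}K_{s',i}\ge2K_{s,i-1}$ for $s\ge4$.

For the asymptotic claims we use induction on $s\ge4$, starting from $K_{2,i}=2$ and $K_{3,i}=2i+2$. Let $\Pi_i=\prod_{l=1}^iK_{s',l}$. By induction, $\log\Pi_i=\Theta(i^t\log2i)$ if $r\ge3$ and $s$ is odd, and $\log\Pi_i=\Theta(i^t)$ otherwise. From (\ref{eq:K}),
\[
0\le\frac{K_{s,i}}{\Pi_i}-\frac{K_{s,i-1}}{\Pi_{i-1}}=\frac{2K_{s-1,i}+O(K_{s-2,i})}{\Pi_i}.
\]

If $s$ is even, then $\log K_{s-1,i}=O(i^{t-1}\log2i)$. If $s$ is odd and $r\ge3$, then $\log K_{s-1,i}=O(i^t)$. In both cases the increments are $O(2^{-\epsilon i})$ for some $\epsilon>0$. Hence
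\[
K_{s,i}=(\mu_s+O(2^{-\epsilon i}))\,\Pi_i
\]
for a constant $\mu_s\ge2$.

If $s$ is exceptional, then orders $s$ and $s-1$ have the same product $\Pi_i$, and $\log K_{s-2,i}=O(i^{t-1}\log2i)$. The increments are now $2\mu_{s-1}+O(2^{-\epsilon i})$. Hence
\[
K_{s,i}=(2\mu_{s-1}i+O(1))\,\Pi_i=(2i+O(1))K_{s-1,i}.
\]
Parts 1--3 follow from these two estimates. \qed

\end{document}
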